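\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\1}{^{-1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Mixing for word patterns]{Mixing for word patterns in finite simple groups of large rank}
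\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which patterns of primitive words mix in the alternating groups. The pattern $(w_0,\dots,w_k)$ mixes if and only if no two of its words are conjugate up to inversion, and the error term in $A_n$ is then $O(n^{-c})$. The main step is to show that a random two-sided translate $(as_0b,\dots,as_kb)$ mixes whenever the permutations $s_i$ pairwise disagree almost everywhere. We prove an analogue of this for classical groups, and deduce that all patterns $(xv_0(y),\dots,xv_k(y))$ with distinct words $v_i$ mix in a sequence of nonabelian finite simple groups if and only if the ranks tend to infinity. In particular, quasirandomness alone does not suffice.
\end{abstract}

\maketitle

\section{Introduction}

Let $w_0,\dots,w_k$ be words in the free group $F$ of rank $r$. We say that the pattern $(w_0,\dots,w_k)$ \textit{mixes} in a sequence of finite groups $G$ if
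\[
\PP_{g\in G^r}\big(w_i(g)\in S_i\text{ for all }i\big)=\prod_{i=0}^k\frac{|S_i|}{|G|}+o(1)
\]
uniformly in $S_0,\dots,S_k\subset G$. A group is \textit{$D$-quasirandom} if its nontrivial irreducible representations have degree at least $D$. Gowers~\cite{G} proved that $(x,y,xy)$ mixes as $D\to\infty$, and asked about other patterns.

For the progression $(x,xy,xy^2)$, mixing was proved by Tao~\cite{T} in $\SL_d(\F_q)$ with $d$ bounded, by Peluse~\cite{P} in all nonabelian finite simple groups, and by Bhangale, Harsha, and Roy~\cite{BHR} in all quasirandom groups. Tao also obtained a partial result for four-term progressions in $\SL_2(\F_q)$, and the pattern $(x,y,xy,yx)$ was analyzed by Bergelson and Tao~\cite{BT} and by Austin~\cite{A}. Each of these arguments is fitted to one short pattern. Tao observed in~\cite{T} that for longer progressions Cauchy--Schwarz seems only to make the average more complicated, and that a general theory of nonabelian patterns appeared to be far off.

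Our first theorem provides such a theory for primitive words in the alternating groups. A word is \textit{primitive} if it belongs to a basis of $F$. These are exactly the words whose values are uniformly distributed in every finite group~\cite{PP}.

\begin{theorem}\label{main}
Let $w_0,\dots,w_k\in F$ be primitive words such that $w_i$ is not conjugate to $w_j$ or $w_j\1$ when $i\neq j$. There exists a $c>0$ such that
\[
\PP_{g\in A_n^r}\big(w_i(g)\in S_i\text{ for all }i\big)=\prod_{i=0}^k\frac{|S_i|}{|A_n|}+O(n^{-c})
\]
for all $S_0,\dots,S_k\subset A_n$. The constants depend only on the words.
\end{theorem}

The hypothesis is necessary: if $w_0$ is conjugate to $w_1^{\pm1}$, let $S_0$ be the set of derangements and $S_1$ its complement. Since $A_n$ is $(n-1)$-quasirandom for $n\geq6$, the error term is a power of the degree of quasirandomness, as in~\cite{P}. The theorem covers progressions of any length, but also patterns such as $(x,y,xy,xy\1,x^2y,xy^2)$, which have no translation invariance.

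Theorem~\ref{main} rests on a mixing result for the translates of a single configuration. By a \textit{classical group of dimension $n$} we mean one of the quasisimple groups $\SL(V)$, $\SU(V)$, $\Sp(V)$, $\Omega(V)$, where $V$ has dimension $n$ over a finite field $\F$ and the bilinear or hermitian form, if there is one, is nondegenerate.

\begin{theorem}\label{trans}
Let $s_0,\dots,s_k\in G$ and $S_0,\dots,S_k\subset G$. Then
\[
\PP_{a,b\in G}\big(as_ib\in S_i\text{ for all }i\big)=\prod_{i=0}^k\frac{|S_i|}{|G|}+O(\ve^c),
\]
with $c>0$ and the implied constant depending only on $k$, in each of the following cases.
\begin{enumerate}
\item[(i)] $G=A_n$, any two of the $s_i$ agree in at most $\delta n$ points, and $\ve=\delta+1/n$.
\item[(ii)] $G$ is a classical group, $\rank(1-u)\geq R$ for every $u$ in the $\F$-span of
\[
\cD=\{s_l\1s_is_j\1s_l:0\leq i,j,l\leq k,\ i\neq j\},
\]
and $\ve=e^{-R}$.
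\end{enumerate}
\end{theorem}

If $s_0,s_1\in A_n$ agree in exactly $\delta n$ points, then $as_0b$ and $as_1b$ both lie in $\{x:x(1)\leq n/2\}$ with probability $(1+\delta)/4+O(1/n)$. Thus (i) says that, for two-sided translates in $A_n$, pairwise mixing implies mixing of all orders. Taking $s_i=s^i$ counts progressions whose difference lies in a single conjugacy class.

Now let $v_0,\dots,v_k$ be arbitrary distinct words in $y=(y_1,\dots,y_r)$, and let $x$ be a further variable. We call $(xv_0(y),\dots,xv_k(y))$ a \textit{word progression}. These are noncommutative counterparts of the polynomial progressions studied in~\cite{P2}.

\begin{corollary}\label{cor1}
For every word progression there exists a $c>0$ such that
\[
\E_{y\in G^r}\bigg|\PP_{x\in G}\big(xv_i(y)\in S_i\text{ for all }i\big)-\prod_{i=0}^k\frac{|S_i|}{|G|}\bigg|^2
\]
is $O(n^{-c})$ when $G=A_n$, and is $O(e^{-cn})$ when $G$ is a classical group of dimension $n$ or a quotient of one. The constants depend only on the words.
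\end{corollary}

Define the \textit{rank} of a nonabelian finite simple group to be $n$ for $A_n$, the Lie rank for the remaining groups of Lie type, and $1$ otherwise.

\begin{corollary}\label{cor2}
All word progressions mix in a sequence of nonabelian finite simple groups if and only if the ranks of the groups tend to infinity.
\end{corollary}

The obstruction in bounded rank is a polynomial identity. For example, the $24$ words $xy_{\pi(1)}y_{\pi(2)}y_{\pi(3)}y_{\pi(4)}$ satisfy the hypothesis of Theorem~\ref{main} but do not mix in $\SL_2(\F_q)$. So no argument using only quasirandomness can prove these results.

We leave open whether Theorem~\ref{main} holds in classical groups of large dimension for patterns other than word progressions. Note also that $e^{-cn}$ is a fixed power of the degree of quasirandomness only when $|\F|$ is bounded.

Section~\ref{not} collects the facts about box norms and characters that we need. Theorem~\ref{trans} is proved in Section~\ref{sec:trans}, Theorem~\ref{main} in Section~\ref{sec:main}, and the two corollaries in Section~\ref{cors}.

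\section{Notation and preliminaries}\label{not}

We write $[n]=\{1,\dots,n\}$, and $c$ denotes a positive constant that may change from line to line. Norms and inner products use the uniform probability measure. A function is \textit{bounded} if it takes values in $[-1,1]$. By multilinearity, our results are equivalent to the same statements for bounded functions $f_i$ in place of the indicators $1_{S_i}$. In both theorems we may assume that $k\geq1$ and $\E f_0=0$, by subtracting the mean from $f_0$ and inducting on $k$.

Let a finite group $\Gamma$ act on the right on a finite set $X$. For $\Phi:X\to\mathbb{R}$ and $H\leq\Gamma$, put
\[
\Pi_H\Phi(x)=\E_{h\in H}\Phi(xh)\qquad\text{and}\qquad\Delta_h\Phi(x)=\Phi(x)\Phi(xh).
\]
If $H_1,\dots,H_d\leq\Gamma$ commute with one another elementwise, define
\begin{equation}\label{box}
[\Phi]_{H_1,\dots,H_d}=\E_x\E_{h_i\in H_i}\Delta_{h_1}\cdots\Delta_{h_d}\Phi(x)=\E_{h_2,\dots,h_d}\|\Pi_{H_1}\Delta_{h_2}\cdots\Delta_{h_d}\Phi\|_2^2.
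\end{equation}
This is the $2^d$th power of a box norm. It is symmetric in the $H_i$, and by the last expression it can only increase when some $H_i$ is replaced by a subgroup.

Part (a) of the next lemma is standard. Part (b) is a simple instance of the concatenation phenomenon of Tao and Ziegler~\cite{TZ}; see also~\cite{K}. We write $H^\beta=\beta H\beta\1$.

\begin{lemma}\label{cs}
Let $H_1,\dots,H_d$ be subgroups of an abelian group $\cH\leq\Gamma$, and let $\Phi$ be bounded.
\begin{enumerate}
\item[(a)] If each $\Phi_i$ is bounded and $H_i$-invariant, then $|\E\,\Phi\Phi_1\cdots\Phi_d|^{2^d}\leq[\Phi]_{H_1,\dots,H_d}$.
\item[(b)] If $B\leq\Gamma$ normalizes $\cH$ and centralizes $H_2,\dots,H_d$, and $\Phi$ is $B$-invariant, then
\[
[\Phi]_{H_1,\dots,H_d}^2\leq\E_{\beta,\beta'\in B}[\Phi]_{H_1^\beta H_1^{\beta'},H_2,\dots,H_d}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz,
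\[
|\E\,\Phi\Phi_1\cdots\Phi_d|^2\leq\|\Pi_{H_d}(\Phi\Phi_1\cdots\Phi_{d-1})\|_2^2=\E_{h\in H_d}\E\,\Delta_h\Phi\,\Delta_h\Phi_1\cdots\Delta_h\Phi_{d-1}.
\]
As $\Delta_h\Phi_i$ is $H_i$-invariant, (a) follows by induction. In (b), the function $\Psi=\Delta_{h_2}\cdots\Delta_{h_d}\Phi$ is bounded and $B$-invariant, so that
\[
\|\Pi_{H_1}\Psi\|_2^4=\langle\E_\beta\Pi_{H_1^\beta}\Psi,\Psi\rangle^2\leq\|\E_\beta\Pi_{H_1^\beta}\Psi\|_2^2=\E_{\beta,\beta'}\|\Pi_{H_1^\beta H_1^{\beta'}}\Psi\|_2^2.
\]
Now average over $h_2,\dots,h_d$ and apply Cauchy--Schwarz.
\end{proof}

Higher-order Fourier analysis on a product of two abelian groups of bounded coprime exponents splits over the factors~\cite{JST,CGS}. We need a version of this principle with polynomial bounds.

\begin{lemma}\label{coprime}
Let $W=Z\times N\leq\Gamma$ be abelian, where $Z$ has exponent dividing $2$ and $N$ has odd order. If $\Phi$ is bounded, then
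\[
[\Phi]_{W,\dots,W,Z,N}\ll[\Phi]_{Z,N}^c,
\]
where the constants depend only on the number of copies of $W$.
\end{lemma}

\begin{proof}
It is enough to treat one copy of $W$, since we can then apply the result to derivatives of $\Phi$ and use Jensen's inequality to remove the copies one at a time. By Jensen's inequality again, applied to the functions $w\mapsto\Phi(xw)$, we may assume that $X=W$.

For $z\in Z$ and $\nu\in N$, set $\gamma(z,\nu)=\E\,\Delta_z\Delta_\nu\Phi$. Then $[\Phi]_{Z,N}=\E\gamma$ and $\delta:=[\Phi]_{W,Z,N}=\E\gamma^2$. When either variable is fixed, $\gamma$ is a positive definite function of the other, so its Fourier coefficients are nonnegative and have sum at most $1$. Write $\gamma(z,\nu)=\sum_{\xi\in\hat N}p_z(\xi)\xi(\nu)$, let $\xi_z$ maximize $p_z$, and let $S=\{z:p_z(\xi_z)\geq\delta/2\}$. Parseval's identity gives $\E_zp_z(\xi_z)\geq\delta$. Hence $|S|\geq\delta|Z|/2$ and
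\[
\frac\delta2\leq\E_{z,\nu}1_S(z)\gamma(z,\nu)\overline{\xi_z(\nu)}\leq\E_\nu\max_{\theta\in\hat Z}\big|\E_z1_S(z)\overline{\xi_z(\nu)}\theta(z)\big|.
\]
Raise this to the fourth power, use H\"older's inequality, replace the maximum by a sum, and expand. We find that the subset $\{(z,\xi_z):z\in S\}$ of $Z\times\hat N$, which we write additively, has at least $(\delta/2)^4|Z|^3$ additive quadruples.

By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality~\cite{TV}, it has a subset $A$ with $|A|\gg\delta^{O(1)}|Z|$ and $|A+A+A|\ll\delta^{-O(1)}|A|$. Let $\Xi$ be the projection of $A$ to $\hat N$. Since $2Z=0$, the set $A+A+A$ contains $(z,\xi_z+2\xi)$ for all $(z,\xi_z)\in A$ and $\xi\in\Xi$. These elements are distinct because $|N|$ is odd. Thus $|\Xi|\ll\delta^{-O(1)}$, and a single $\xi$ equals $\xi_z$ for $\gg\delta^{O(1)}|Z|$ elements $z\in S$. For this $\xi$,
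\[
\delta^{O(1)}\ll\E_zp_z(\xi)=\E_\nu\overline{\xi(\nu)}\,\E_z\gamma(z,\nu)\leq\E\gamma,
\]
because $\E_z\gamma(z,\nu)\geq0$ for every $\nu$.
\end{proof}

If $H\leq G$, Schur's lemma shows that $\E_{b\in G}\Pi_{H^b}$ acts on an irreducible representation of $G$ with character $\chi$ as the scalar $\E_{t\in H}\chi(t)/\chi(1)$. So for bounded $f$ on $G$ of mean zero,
\begin{equation}\label{schur}
\E_{a,b\in G}|\E_{t\in H}f(atb)|^2\leq\max_{\chi\neq1}\E_{t\in H}\frac{\chi(t)}{\chi(1)}.
\end{equation}

We use two character bounds. Let $\fix(t)$ be the number of fixed points of a permutation $t$ of $[n]$, and let $\varphi=\max(1,\fix(t))$. M\"uller and Schlage-Puchta~\cite[Theorems B and 1]{MS} proved that, for large $n$, every irreducible character of the symmetric group satisfies $|\chi(t)|\leq\chi(1)^{1-\log(n/\varphi)/(32\log n)}$. If $t\in A_n$ has two cycles of the same length, then its class does not split in $A_n$, so its character ratios in $A_n$ are character ratios of the symmetric group. For such $t$, large $n$, and nontrivial irreducible characters $\chi$ of $A_n$, we therefore have
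\begin{equation}\label{ms}
\frac{|\chi(t)|}{\chi(1)}\leq\left(\frac{\max(1,\fix(t))}{n}\right)^{1/40}.
\end{equation}

In a classical group of dimension $n$, let $\supp(t)$ be the codimension of the largest eigenspace of $t$ over $\overline\F$. Larsen and Tiep~\cite[Theorem A and Sections 5--6]{LT} proved that $|\chi(t)|\leq\chi(1)^{1-c\supp(t)/n}$ for an absolute $c>0$. Nontrivial irreducible characters have $\chi(1)\geq e^{cn}$ by~\cite{LaS}, and so they satisfy
\begin{equation}\label{lt}
\frac{|\chi(t)|}{\chi(1)}\leq e^{-c\rank(t-1)}\qquad\text{whenever }\rank(t-1)\leq n/2.
\end{equation}

\section{Proof of Theorem~\ref{trans}}\label{sec:trans}

We must bound
\[
\Lambda(s_0,\dots,s_k)=\E_{a,b\in G}\prod_{i=0}^kf_i(as_ib).
\]
The arguments of~\cite{T,P,BHR} apply Cauchy--Schwarz over the whole group. We apply it only over small abelian subgroups, so that the result is a box norm. The subgroups are chosen inside a wreath product, where Lemma~\ref{cs}(b) turns all directions of the box norm into one group $Z\times N$. Lemma~\ref{coprime} then leaves just two directions, and these can be handled with representation theory.

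Let $\ell$ be a large power of $6$, let $Y$ be the direct power of $\Z/6\Z$ of order $\ell$, and put $m=\ell^{k+1}$. Regard $A_m$ as acting on $Y^{k+1}$, with coordinates $y_0,\dots,y_k$. It has the following subgroups.
\begin{itemize}
\item $L\cong A_\ell$ consists of the even permutations of the coordinate $y_0$.
\item $Z\leq L$ and $N\leq L$ consist of the translations of $y_0$ by $3Y$ and by $2Y$. They have exponents $2$ and $3$, and orders at least $\ell^{1/3}$.
\item For $i\in[k]$, the group $B_i\cong Y$ consists of the translations of $y_i$.
\item If $C$ is a conjugate of $Z$ or $N$ in $L$ and $i\in[k]$, then $C^{(i)}$ consists of the maps
\[
(y_0,y_1,\dots,y_k)\mapsto(\phi(y_i)(y_0),y_1,\dots,y_k)\qquad\text{with }\phi:Y\to C.
\]
\end{itemize}
The group $C^*=C^{(1)}\cdots C^{(k)}$ is abelian and contains $C$. The group $B_i$ normalizes $C^{(i)}$, and it centralizes $L$ and $C^{(j)}$ for $j\neq i$.

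Call a pair $\beta,\beta'\in B_i$ \textit{good} if $\beta\1\beta'$ has order $6$. All but a proportion $2\ell^{-1/3}$ of pairs are good. For a good pair,
\begin{equation}\label{cob}
\text{each $z\in C$ equals }(\beta p\beta\1)(\beta'p{\beta'}\1)\1\text{ for some }p\in C^{(i)}.
\end{equation}
Indeed, view $\beta$ and $\beta'$ as elements of $Y$, pick a homomorphism $\lambda:Y\to\Z/6\Z$ with $\lambda(\beta'-\beta)=1$, and let $p$ correspond to $\phi(y)=z^{\lambda(y)}$. Then $\phi(y-\beta)\phi(y-\beta')\1=z$ for all $y$.

An \textit{$\eta$-random} subset $J\subset[M]$ is one that omits each element independently with probability $\eta$. We regard $L^J$ as a subgroup of $L^M$.

\begin{proposition}\label{prop}
Let $G$ be a finite group with a subgroup $K=A_m^M$, and let $s_0=1,s_1,\dots,s_k\in G$. Suppose that the $k+1$ groups $s_iKs_i\1$ commute with one another, and that the same holds for the groups $s_i\1Ks_i$. Let $f_1,\dots,f_k$ be bounded functions on $G$, and let $\Phi$ be a bounded function on $G\times G$ with $\Phi(at,t\1b)=\Phi(a,b)$ for all $t\in K$ normalizing $L^M$. Then
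\[
\bigg|\E_{a,b}\Phi(a,b)\prod_{i=1}^kf_i(as_ib)\bigg|\ll\Big(\E_J\E_{a,b}|\E_{t\in L^J}\Phi(at,b)|^2\Big)^c,
\]
where $J$ is $\eta$-random for some $\eta\ll\ell^{-1/40}$. The constants depend only on $k$.
\end{proposition}

\begin{proof}
Call the left-hand side $\Lambda$. Let $\Gamma=G\times G$ act on $X=G\times G$ by $(a,b)(t,t')=(at,{t'}\1b)$. Fix conjugates $P=\prod_jP_j$ of $Z^M$ and $Q=\prod_jQ_j$ of $N^M$ in $L^M$, and define $P^{(i)},P^*,Q^{(i)},Q^*\leq K$ coordinatewise. For $I\subset[M]$, put $P_I=\prod_{j\in I}P_j$ and $Q_I=\prod_{j\in I}Q_j$, and let $W_I=P_I\times Q_I\leq\Gamma$.

The function $f_i(as_ib)$ is invariant under
\[
H_i=\{(p\cdot s_iqs_i\1,\ s_i\1ps_i\cdot q):p\in P^{(i)},\ q\in Q^{(i)}\}.
\]
By hypothesis, the $H_i$ are subgroups of the abelian group
\[
\cH=\Big(P^*\prod_{i=1}^ks_iQ^*s_i\1\Big)\times\Big(Q^*\prod_{i=1}^ks_i\1P^*s_i\Big).
\]
Lemma~\ref{cs}(a), with two additional constant functions, gives
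\[
\Lambda^{2^{k+2}}\leq[\Phi]_{H_1,\dots,H_k,P\times1,1\times Q}.
\]

Embed $B_i^M$ diagonally in $\Gamma$. It preserves $\Phi$, normalizes $\cH$, and centralizes $P\times Q$ and every $H_j$ with $j\neq i$. When it conjugates an element of $H_i$, the factors $s_iqs_i\1$ and $s_i\1ps_i$ are unchanged. So~(\ref{cob}) shows that $H_i^\beta H_i^{\beta'}$ contains $W_{I_i}$, where $I_i$ is the set of coordinates in which $\beta,\beta'\in B_i^M$ form a good pair. We apply Lemma~\ref{cs}(b) for $i=1,\dots,k$ in turn, each time passing to the subgroup $W_{I_i}$. With $I=I_1\cap\dots\cap I_k$, this gives
\[
\Lambda^{2^{2k+2}}\leq\E_I[\Phi]_{W_I,\dots,W_I,P_I\times1,1\times Q_I}.
\]
The set $I$ is $O(\ell^{-1/3})$-random, and its distribution does not depend on $P$ or $Q$. Applying Lemma~\ref{coprime} and averaging over independent conjugates $P$ and $Q$, we get
\begin{equation}\label{two}
\Lambda\ll\big(\E_I\E_{P,Q}[\Phi]_{P_I\times1,1\times Q_I}\big)^c.
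\end{equation}

Put $\eta_0=2\ell^{-1/40}$, and let $J_1,J_2,J_3$ be independent $\eta_0$-random sets. Nontrivial elements of $Z$ and $N$ have no fixed points on $Y$. So by~(\ref{ms}), for each nontrivial irreducible character $\chi$ of $L$, the averages of $\chi/\chi(1)$ over $Z$ and over $N$ are at most $\eta_0$. We also have $1/\chi(1)\leq\eta_0$.

For an irreducible representation $\rho$ of $L^I$, let $|\rho|$ be the number of its nontrivial tensor factors. On $\rho$, the operator $\E_P\Pi_{P_I}$ is a scalar of size at most $\eta_0^{|\rho|}$, while $\E_{J_1}\Pi_{L^{I\cap J_1}}$ is exactly $\eta_0^{|\rho|}$. Hence $\E_P\Pi_{P_I}\leq\E_{J_1}\Pi_{L^{I\cap J_1}}$ in every unitary representation, and similarly for $Q$. Using this in each of the two directions in~(\ref{box}), and then passing to subgroups, we obtain
\[
\E_{P,Q}[\Phi]_{P_I\times1,1\times Q_I}\leq\E_{J_1,J_2}[\Phi]_{H\times1,1\times H},\qquad\text{where }H=L^{I\cap J_1\cap J_2}.
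\]

Given $a$ and $b$, define $\phi$ on $H$ by $\phi(t)=\Phi(at,b)$. Let $\hat\phi(\rho)=\E_t\phi(t)\rho(t)$, and let $d_\rho$ be the degree of $\rho$. The invariance of $\Phi$ gives $\Phi(at,{t'}\1b)=\phi(t{t'}\1)$. By Parseval's identity,
\[
[\Phi]_{H\times1,1\times H}=\E_{a,b}\E_{u\in H}|\E_{t\in H}\phi(ut)\phi(t)|^2\leq\E_{a,b}\sum_\rho d_\rho\|\hat\phi(\rho)\|_{HS}^4.
\]
Since $\|\hat\phi(\rho)\|_{HS}^2\leq1/d_\rho\leq\eta_0^{|\rho|}$, the sum is at most
\[
\sum_\rho\eta_0^{|\rho|}d_\rho\|\hat\phi(\rho)\|_{HS}^2=\E_{J_3}\|\Pi_{L^J}\phi\|_2^2,\qquad\text{where }J=I\cap J_1\cap J_2\cap J_3.
\]
Substituting into~(\ref{two}) proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trans}(i)]
Call $\Omega\subset[n]$ a \textit{block} if $|\Omega|=m$, the sets $s_i\Omega$ are pairwise disjoint, and the sets $s_i\1s_0\Omega$ are pairwise disjoint. Given a block, apply Proposition~\ref{prop} to the elements $s_0\1s_i$, with $M=1$, with $K$ the alternating group on $\Omega$, and with
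\[
\Phi(a,b)=\tfrac12\big(f_0(ab)-\E_{t\in L}f_0(atb)\big).
\]
Only $J=\emptyset$ contributes to the resulting bound, so
\begin{equation}\label{move}
\Lambda(s_0,\dots,s_k)=\E_{t\in L}\Lambda(s_0t,s_1,\dots,s_k)+O(m^{-c}).
\end{equation}

Discard the $O(\delta n)$ points $p$ for which the $s_ip$ are not distinct or the $s_i\1s_0p$ are not distinct. Join two remaining points $p,p'$ if $s_ip=s_jp'$ or $s_i\1s_0p=s_j\1s_0p'$ for some $i\neq j$. This graph has degree $O(1)$, so it splits into $O(1)$ independent sets. Cutting these up gives disjoint blocks that cover all but $O(\delta n+m)$ points.

Whether $\Omega$ is a block depends on $s_0$ only through $s_0\Omega$. We can therefore apply~(\ref{move}) to each of our blocks in succession. If $H$ is the product of the corresponding copies of $L$, this gives
\[
\Lambda(s_0,\dots,s_k)=\E_{t\in H}\Lambda(s_0t,s_1,\dots,s_k)+O(nm^{-1-c}).
\]
Every $t\in H$ has two cycles of the same length, and $\E_{t\in H}\fix(t)\ll n/\ell+\delta n+m$. By Cauchy--Schwarz, (\ref{schur}), (\ref{ms}), and Jensen's inequality, the first term on the right is $O((1/\ell+\delta+m/n)^{1/80})$. Taking $m\asymp n^{1-c'}$ for a small enough $c'>0$ finishes the proof.
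\end{proof}

\begin{proof}[Proof of Theorem~\ref{trans}(ii)]
We may assume that $R$, and hence $n=\dim V$, is large. Let $\langle\cdot,\cdot\rangle$ be the $G$-invariant pairing on $V\times V'$, linear in the first variable, where $V'=V^*$ if $G=\SL(V)$ and $V'=V$ otherwise. Put $d=|\cD|+1$, and note that $\cD=\cD\1$.

We first find vectors $e_1,\dots,e_\nu\in V$ and $e'_1,\dots,e'_\nu\in V'$, with $R\ll\nu\leq R/4$, such that
\[
\langle e_i,e_j'\rangle=1_{i=j}\qquad\text{and}\qquad\langle he_i,e_j'\rangle=0\quad\text{for all }h\in\cD.
\]
If $G\neq\SL(V)$, we also require $\langle he_i,e_j\rangle=\langle he_i',e_j'\rangle=0$ for all $h\in\cD\cup\{1\}$. In the orthogonal case, we require all the vectors to be singular.

Suppose that $j$ pairs have been found. The conditions relating the next pair $(e,e')$ to the earlier ones confine it to a product $U\times U'$ of subspaces, each of codimension at most $2dj$. Apart from $\langle e,e'\rangle=1$, there remain at most $4d$ conditions. They are $\F$-valued, and are homogeneous quadratic over the prime field. By Warning's second theorem~\cite{W}, a solvable polynomial system over $\F_p$ whose degrees sum to $\Delta$ has solution density at least $p^{-\Delta}$. So these conditions hold on a proportion $\alpha\geq|\F|^{-8d}$ of $U\times U'$.

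Let $O\subset U$ and $O'\subset U'$ be the sets cut out by the conditions involving only $e$ and only $e'$, and let $\psi$ be a nontrivial additive character of $\F$. The proportion of $U\times U'$ satisfying all of our conditions is
\[
\E_{\lambda_1,(\lambda_h)_{h\in\cD}}\psi(-\lambda_1)\,\E_{e,e'}1_O(e)1_{O'}(e')\,\psi\Big(\Big\langle\Big(\lambda_1+\sum_{h\in\cD}\lambda_hh\Big)e,e'\Big\rangle\Big),
\]
where the $\lambda$'s range over $\F$. The terms with $\lambda_1=0$ contribute $\alpha/|\F|$. If $\lambda_1\neq0$, the form inside $\psi$ has rank at least $R-4dj$ on $U\times U'$, and Cauchy--Schwarz bounds the inner average by $|\F|^{-(R-4dj)/2}$. So the next pair exists as long as $R-4dj>16d+2$. This produces the required vectors.

Let $A_\nu$ act on $V$ as follows. If $G=\SL(V)$, it permutes the $e_i$ and fixes the common kernel of the $e_i'$. Otherwise, it permutes the $e_i$ and the $e_i'$ simultaneously and fixes their orthogonal complement, so that it acts by isometries. Since $A_\nu$ is perfect, it lies in $G$. By construction, $(t-1)h(t'-1)=0$ for all $t,t'\in A_\nu$ and $h\in\cD$. As $\cD=\cD\1$, it follows that $A_\nu$ commutes with $hA_\nu h\1$ for every $h\in\cD$.

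Fix $\ell$, depending only on $k$, so that $\eta\leq1/2$ in Proposition~\ref{prop}. Apply the proposition to the elements $s_0\1s_i$, with $M=\lfloor\nu/m\rfloor$, $K=A_m^M\leq A_\nu$, and $\Phi(a,b)=f_0(ab)$. By~(\ref{schur}) and~(\ref{lt}),
\[
|\Lambda(s_0,\dots,s_k)|\ll\big(\E_J\E_{t\in L^J}e^{-c\rank(t-1)}\big)^c.
\]
The $M$ coordinates of $t$ are independent, each is nontrivial with probability at least $1/3$, and each nontrivial one adds at least $1$ to $\rank(t-1)$. So the right-hand side is $O(e^{-cM})$, and $M\gg R$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

A general pattern is not invariant under two-sided translation. Instead, we use that the Schreier graph of a random $g\in A_n^r$ is locally a tree. Near $m$ marked points it can be rewired by a direct power of $A_m$, and Theorem~\ref{trans} applies inside this group. We will deduce that the conditional expectation of $\prod_{i\geq1}f_i(w_i(g))$ given $w_0(g)$ is much smoother than the $f_i$ are, and then iterate.

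Throughout this section $n$ is large, $m=\ell^{k+1}\asymp n^{1/8}$, and $K=A_m$.

\subsection*{Almost invariant sets}
Let $\cA$ be the Boolean algebra of sets $U\subset F$ such that $uU\triangle U$ is finite for all $u\in F$, and let $\cA_i=\{U\in\cA:w_iU=U\}$. For each $i$, fix a basis of $F$ containing $w_i$. It defines a Cayley tree, with an edge $\{v,xv\}$ labeled $x$ for each $v\in F$ and each basis element $x$. We call this the \textit{$i$th tree}. Deleting an edge leaves two \textit{half-trees}. In any of these trees, $\cA$ consists of the sets with finite edge boundary.

\begin{lemma}\label{free}
If $i\neq j$, then $\cA_i$ and $\cA_j$ generate $\cA$.
\end{lemma}

\begin{proof}
We identify $\cA$ with the algebra of clopen subsets of the end compactification of $F$. By compactness, it suffices to show that $\cA_i\cup\cA_j$ separates points. In the $i$th tree, the half-trees of every edge not labeled $w_i$ belong to $\cA_i$. So two points that are not separated by $\cA_i$ lie in the closure of one coset $\langle w_i\rangle v$.

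Suppose that they also lie in the closure of $\langle w_j\rangle v'$. Then the two cosets share either two elements or an end. Each coset is at finite Hausdorff distance from a geodesic line. So in both cases there is a $u\in F$ such that $w_i^av=uw_j^bv'$ for at least two pairs $(a,b)$. Hence $w_i$ and $uw_ju\1$ have a common nontrivial power. Primitive elements generate maximal cyclic subgroups, so $w_i=uw_j^{\pm1}u\1$, a contradiction.
\end{proof}

For a finite subalgebra $\cB\subset\cA$, let $K(\cB)$ be the group of $\cB$-measurable functions $F\to K$. It is a product of copies of $K$, one for each atom. For $t\in K$ and $U\in\cB$, let $t_U$ be the function equal to $t$ on $U$ and to $1$ elsewhere. For $C\leq K$, put $C_U=\{t_U:t\in C\}$.

\begin{lemma}\label{local}
Let $\cB$ be generated by finite subalgebras $\cB_0$ and $\cB_1$, and let $K(\cB)$ act on a finite set $X$. Suppose that $U_0\in\cB_0$, $U_1\in\cB_1$, and $U_2,\dots,U_k\in\cB$ satisfy $U_0\cap U_i=E$ for all $i\geq1$. Let $\Phi_0$ be $K(\cB_0)$-invariant with $\Pi_{K_E}\Phi_0=0$, let $\Phi_1$ be $K(\cB_1)$-invariant, and let $\Phi_i$ be bounded and $K_{U_i}$-invariant for $i\geq2$. Then
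\[
|\E\,\Phi_0\Phi_1\cdots\Phi_k|\ll m^{-c}\|\Phi_0\|_2\|\Phi_1\|_2,
\]
with constants depending only on $k$.
\end{lemma}

\begin{proof}
We first show that if $\Psi_i$ is bounded and $K_{U_i}$-invariant for $0\leq i\leq k$, and $\Pi_{K_E}\Psi_0=0$, then
\begin{equation}\label{bdd}
|\E\,\Psi_0\cdots\Psi_k|\ll m^{-c}.
\end{equation}
Use the subgroups of $K$ from Section~\ref{sec:trans}. Let $\cH$ be the abelian group of $Z^*$-valued functions in $K(\cB)$, and apply Lemma~\ref{cs}(a) with $H_i=(Z^{(i)})_{U_i}$. Then apply Lemma~\ref{cs}(b) with $B=(B_i)_{U_0}$ for each $i$ in turn. For a good pair, $H_i^\beta H_i^{\beta'}$ contains $Z_E$ by~(\ref{cob}). Therefore
\[
|\E\,\Psi_0\cdots\Psi_k|^{4^k}\leq[\Psi_0]_{Z_E,\dots,Z_E}+O(\ell^{-1/3}).
\]
The same holds with $b\1Zb$ in place of $Z$, for any $b\in K$. The average over $b$ of the first term on the right is
\[
\E_{x\in X}\E_{z_1,\dots,z_k\in Z}\E_{a,b\in K}\prod_{\omega\in\{0,1\}^k}\Psi_0\big(x\cdot(az_1^{\omega_1}\cdots z_k^{\omega_k}b)_E\big).
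\]
With probability $1-O(\ell^{-1/3})$, the $2^k$ products $z_1^{\omega_1}\cdots z_k^{\omega_k}$ are distinct, and then no two of them agree at any point. The function $t\mapsto\Psi_0(xt_E)$ has mean zero on $K$. So~(\ref{bdd}) follows from Theorem~\ref{trans}(i) for $A_m$.

By Cauchy--Schwarz over the orbits, it suffices to prove the lemma when the action is transitive. We claim that, for any $K(\cB_0)$-invariant $\Psi_0$ and $K(\cB_1)$-invariant $\Psi_1$, we then have
\begin{equation}\label{pair}
|\E\Psi_0\Psi_1-\E\Psi_0\E\Psi_1|\leq(m-1)^{-1/2}\|\Psi_0\|_2\|\Psi_1\|_2.
\end{equation}
To prove this, we average over a conjugacy class, as in~\cite{P}. Consider a nontrivial irreducible representation of $K(\cB)$. Its tensor factor at some atom $U\cap U'$ has a nontrivial character $\chi$, where $U$ and $U'$ are atoms of $\cB_0$ and $\cB_1$. In this representation, Schur's lemma gives
\[
\E_{t\in K}t_U\Pi_{K_{U'}}t_U\1=\E_{u\in K}\frac{\chi(u)}{\chi(1)}u_{U'\setminus U},
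\]
which has norm at most $1/\chi(1)$. Multiplying on both sides by $\Pi_{K_U}$ shows that $\|\Pi_{K_{U'}}\Pi_{K_U}\|^2\leq1/(m-1)$. Decomposing the mean zero functions on $X$ into irreducibles yields~(\ref{pair}).

Now normalize $\|\Phi_0\|_2=\|\Phi_1\|_2=1$. For $\lambda\geq1$, put $\Phi_0'=\Phi_01_{|\Phi_0|\leq\lambda^2}$ and $\Phi_1'=\Phi_11_{|\Phi_1|\leq\lambda}$. Then $\|\Phi_0-\Phi_0'\|_1\leq\lambda^{-2}$ and $\|\Phi_1-\Phi_1'\|_1\leq\lambda\1$. By~(\ref{pair}) applied to absolute values, replacing $\Phi_0,\Phi_1$ by $\Phi_0',\Phi_1'$ changes the average by $O(\lambda\1+m^{-1/2})$. Next, $\|\Pi_{K_E}\Phi_0'\|_1=\|\Pi_{K_E}(\Phi_0'-\Phi_0)\|_1\leq\lambda^{-2}$. So replacing $\Phi_0'$ by $\Phi_0'-\Pi_{K_E}\Phi_0'$ costs at most $\lambda\1$. This last function is $K_{U_0}$-invariant, because $K_{U_0}$ normalizes $K_E$. Thus~(\ref{bdd}) bounds the remaining average by $O(\lambda^3m^{-c})$. We finish by taking $\lambda$ to be a small power of $m$.
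\end{proof}

\subsection*{Rewiring}
Let $p\in[n]^\nu$ be a tuple of marked points. For $\sigma\in A_n$, call $(\sigma,p)$ \textit{$R$-separated} if the points $\sigma^ip_j$ with $|i|\leq R$ and $j\in[\nu]$ are distinct. For $g\in A_n^r$, define $\pi:F\times[\nu]\to[n]$ by $\pi(u,j)=u(g)p_j$. For $T\subset F$, call $(g,p)$ \textit{$T$-free} if $\pi$ is injective on $T\times[\nu]$.

Let $\kappa(\sigma)$ be the number of points in cycles of $\sigma$ of length at most $2R$. Then $\E\kappa(\sigma)^2\ll_R1$, and a random pair $(\sigma,p)$ is $R$-separated with probability $1-O_R(\nu^2/n)$. The next lemma uses the exposure method of Broder and Shamir~\cite{BS}.

\begin{lemma}\label{expose}
Let $\nu\leq m$, and let $T$ be the ball of radius $R$ about $1$ in the $i$th tree.
\begin{enumerate}
\item[(a)] If $(\sigma,p)$ is $R$-separated, then conditionally on $w_i(g)=\sigma$, the probability that $(g,p)$ is not $T$-free is $O_R(\nu(\nu+\kappa(\sigma))/n)$.
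\item[(b)] If $\omega_1,\dots,\omega_d\in T\times[\nu]$ lie in distinct $\langle w_i\rangle$-orbits and $(g,p)$ is uniform, then $(w_i(g),\pi(\omega_1),\dots,\pi(\omega_d))$ is within $O_R(\nu^2/n)$ of uniform in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
The values at $g$ of the elements of any basis are independent and uniform. The set $T\times[\nu]$ is a union of $O_R(\nu)$ segments of $\langle w_i\rangle$-orbits. Given $\sigma$ and $p$, reveal their images under $\pi$ one at a time, moving away from the roots. Each new segment is entered along an edge not labeled $w_i$. If there has been no collision so far, the image of the entry point is uniform among all but $O_R(\nu)$ points, and the rest of the segment is then determined by $\sigma$. A collision occurs for only $O_R(\nu+\kappa(\sigma))$ of the choices. This proves (a). It also couples the entry points with independent uniform points, except on an event of probability $O_R(\nu^2/n)$. Since each $\pi(\omega_j)$ is a fixed power of $\sigma$ applied to a different entry point or marked point, (b) follows.
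\end{proof}

Now take $\nu=m$. If $p$ has distinct entries and $t\in K$, let $t[p]\in A_n$ send each $p_j$ to $p_{t(j)}$ and fix all other points. Let $\cC\subset\cA$ be a finite subalgebra, let $T$ be a ball about $1$ in the $0$th tree that contains the boundary edges of all sets in $\cC$, and let $X$ be the set of $T$-free pairs. For $\phi\in K(\cC)$, define $(g,p)\phi=(g',p')$ by setting $p'_j=p_{\phi(1)j}$ and
\begin{equation}\label{rewire}
u(g')=u(g)\prod_{v:\,\phi(uv)\neq\phi(v)}\big(\phi(uv)\phi(v)\1\big)[v(g)p]
\end{equation}
for each $u$ in the $0$th basis. The factors in the product have disjoint supports.

The effect of $\phi$ is to replace $\pi(v,j)$ by $\pi(v,\phi(v)j)$ for all $v\in T$, and to leave alone those edges of the Schreier graph that do not come from edges of $T$. So this is a right action of $K(\cC)$ on $X$. If $T$ is large enough in terms of $\cC$, then~(\ref{rewire}) also holds for $u=w_0,\dots,w_k$. Indeed, a path spelling $u$ either avoids the modified edges or is the image of a path in $T\times[m]$.

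We measure the smoothness of a function $f$ on $A_n$ by
\[
\cE_R(f)=\max_{t\in K}\Big(\E_{\sigma\in A_n,\,p\in[n]^m}1_{(\sigma,p)\text{ is $R$-separated}}\,|f(\sigma)-f(\sigma t[p])|^2\Big)^{1/2}.
\]
This is nonincreasing in $R$.

\begin{proposition}\label{smooth}
For every $R$ there is an $R'\geq R$, independent of $n$, with the following property. If $f_1,\dots,f_k$ are bounded functions on $A_n$ and
\[
h(\sigma)=\E\Big(\prod_{i=1}^kf_i(w_i(g))\ \Big|\ w_0(g)=\sigma\Big),
\]
then
\[
\cE_{R'}(h)\ll_Rm^{-c}\max_{i\geq1}\cE_R(f_i)+\frac{m^2}{n}.
\]
Here $c>0$ depends only on $k$.
\end{proposition}

\begin{proof}
In the $0$th tree, let $E_0$ be the half-tree of the edge $\{1,w_0\}$ that contains $w_0$. By Lemma~\ref{free}, there is a finite subalgebra of $\cA_0$ which, together with any one $\cA_i$ with $i\geq1$, generates an algebra containing $E_0$. Let $U_0$ be its atom containing $1$, and put $E=E_0\cap U_0$. Then for each $i\geq1$ there is a $U_i\in\cA_i$ with $U_0\cap U_i=E$.

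By Lemma~\ref{free} again, there are finite subalgebras $\cB_i\subset\cA_i$ with $U_i\in\cB_i$ such that, for each $i\geq1$, the algebra generated by $\cB_0$ and $\cB_i$ contains all of $U_0,\dots,U_k$. Let $\cB$ be generated by $\cB_0,\dots,\cB_k$. Let $\cC$ be generated by the half-trees, in all $k+1$ trees, of the boundary edges of sets in $\cB$. Then $\cC$ is finite and contains $\cB$. Take $T$ as above, with radius $R'$ sufficiently large in terms of $\cC$ and $R$. By Lemma~\ref{expose}, $X$ contains at least half of all pairs $(g,p)$. Norms below are taken on $X$.

For $i\geq1$, put $\Phi_i(g,p)=f_i(w_i(g))$ and $\bar\Phi_i=\Pi_{K(\cB)}\Phi_i$. By~(\ref{rewire}), $\Phi_i$ is $K_U$-invariant for all $U\in\cA_i\cap\cC$. We claim that
\begin{equation}\label{var}
\|\Phi_i-\bar\Phi_i\|_2\ll\cE_R(f_i).
\end{equation}
By removing its jumps in the $i$th tree one at a time, we can write any $\phi\in K(\cB)$ as a product of $O(1)$ elements $t_U$. Here $U\in\cC$ is either $F$ or the half-tree of an edge $\{v,xv\}$ that contains $xv$. Such an element fixes $\Phi_i$ unless $x=w_i$. In that case it replaces $w_i(g)$ by $w_i(g)t[v(g)p]$. The pair $(w_i(g),v(g)p)$ is uniform when $(g,p)$ is, and it is $R$-separated on $X$ because $T$ is large. So $t_U$ moves $\Phi_i$ by $O(\cE_R(f_i))$ in norm, and~(\ref{var}) follows from the triangle inequality.

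Write $\sigma=w_0(g)$. Let $\tilde h$ be the conditional expectation on $X$ of $\Phi_1\cdots\Phi_k$ given $(\sigma,p)$, and let $\Phi_0=\tilde h-\Pi_{K_E}\tilde h$. By~(\ref{rewire}), the element $t_E$ sends $(\sigma,p)$ to $(\sigma t[p],p)$. So $\Phi_0$ is a function of $(\sigma,p)$, and it is symmetric in the entries of $p$. The group $K(\cB_0)$ fixes $\sigma$ and only permutes the entries of $p$, so it preserves $\Phi_0$. Moreover, $\Phi_0$ is orthogonal to the $K_E$-invariant function $\bar\Phi_1\cdots\bar\Phi_k$. Hence
\[
\|\Phi_0\|_2^2=\E\,\Phi_0\Phi_1\cdots\Phi_k=\sum_{i=1}^k\E\,\Phi_0\,(\Phi_i-\bar\Phi_i)\prod_{1\leq j<i}\bar\Phi_j\prod_{j>i}\Phi_j.
\]
Apply Lemma~\ref{local} to the $i$th term, with $\cB_i$ in the role of $\cB_1$. Together with~(\ref{var}), this gives $\|\Phi_0\|_2\ll m^{-c}\max_i\cE_R(f_i)$.

It remains to pass from $\tilde h$ to $h$. For $R'$-separated $(\sigma,p)$, let $\ve(\sigma,p)$ be the conditional probability that $(g,p)\notin X$, and set $\ve=0$ for other pairs. Then $|h-\tilde h|\leq2\ve$ on $X$, and $\E\ve^2\ll_Rm^4/n^2$ by Lemma~\ref{expose}(a). So for every $t\in K$,
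\[
\|h(\sigma)-h(\sigma t[p])\|_2\leq2\|\Phi_0\|_2+O_R(m^2/n).
\]
Up to a constant factor, this bounds the contribution to $\cE_{R'}(h)$ of the pairs with $\ve\leq1/2$. The pairs with $\ve>1/2$ have measure $O_R(m^4/n^2)$, which completes the proof.
\end{proof}

\subsection*{Short cycles}
The quantity $\cE_R$ does not detect dependence on the short cycles of a permutation, so one more lemma is needed. Let $\Sigma$ be the shift $(i,j)\mapsto(i+1,j)$ on $\Z\times[\nu]$. Call a finitely supported even permutation $\theta$ of $\Z\times[\nu]$ \textit{acyclic} if $\Sigma\theta$ has no finite orbit. If $(\sigma,p)$ is $R$-separated, with $R$ large in terms of $\theta$, let $\theta[\sigma,p]\in A_n$ be the permutation obtained by transporting $\theta$ along $\pi:(i,j)\mapsto\sigma^ip_j$. On the remaining pairs, which have probability $O(1/n)$, define it arbitrarily. Below, $\tau$ denotes a uniformly random $3$-cycle in $A_n$.

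\begin{lemma}\label{acyclic}
Let $f$ be a bounded function on $A_n$ with $\E_{\sigma,\tau}|f(\sigma)-f(\sigma\tau)|^2\ll1/n$. If $\theta$ is acyclic, then
\[
\E_{\sigma,p}|f(\sigma)-f(\sigma\theta[\sigma,p])|^2\ll_{\theta,\nu}1/n.
\]
\end{lemma}

\begin{proof}
For any acyclic $\theta$, each orbit of $\Sigma\theta$ contains the left tail of exactly one line $\Z\times\{j\}$. So there are $\nu$ orbits; let $\omega_1,\dots,\omega_\nu$ represent them. The map
\[
(\sigma,p)\mapsto(\sigma\theta[\sigma,p],\pi(\omega_1),\dots,\pi(\omega_\nu))
\]
is injective on sufficiently separated pairs. Indeed, by following the new permutation from the new marked points, we recover $\pi$ on the support of $\theta$ and on $\{0\}\times[\nu]$.

Suppose that $\gamma$ is a $3$-cycle whose points lie in three different orbits of $\Sigma\theta$. Then $\theta\gamma$ is acyclic. Taking these three points among the $\omega_j$, injectivity and the hypothesis on $f$ give
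\[
\E_{\sigma,p}|f(\sigma\theta[\sigma,p])-f(\sigma(\theta\gamma)[\sigma,p])|^2\ll1/n.
\]
It therefore suffices to connect $1$ to $\theta$ by finitely many such steps, and we may increase $\nu$ in order to do so.

Let $a_1,\dots,a_d$ be the support of $\theta$, and take points $b_1,b_1',\dots,b_d,b_d'$ on $2d$ new lines. Put $\gamma_j=(b_j\ a_j\ b_j')$ and $\zeta=\gamma_1\cdots\gamma_d$. The steps $\gamma_j$ connect $1$ to $\zeta$ and $\theta$ to $\theta\zeta$. Now $\theta\zeta=\zeta\theta'$, where $\theta'=\zeta\1\theta\zeta$ is an even permutation of the $b_j$. For any permutation $\theta''$ of the $b_j$, the backward orbit of $b_j$ under $\Sigma\zeta\theta''$ stays on its own line, so the $b_j$ lie in distinct orbits. Writing $\theta'$ as a product of $3$-cycles on the $b_j$ thus connects $\zeta$ to $\zeta\theta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f_0,\dots,f_k$ be bounded with $\E f_0=0$, and put $\delta=|\E_g\prod_if_i(w_i(g))|$. We replace the functions by dual functions, a device familiar from the degree-lowering method that originates in~\cite{P2}.

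Let $h_i$ be the conditional expectation of $\prod_{j\neq i}f_j(w_j(g))$ given $w_i(g)$. For $i\geq1$, replacing $f_i$ by $h_i$ turns the average into $\|h_i\|_2^2\geq\delta^2$. Replacing $f_0$ by $(h_0-\E h_0)/2$ turns it into $\Var(h_0)/2\geq\delta^2/2$, and keeps $f_0$ of mean zero. The hypothesis on the words is symmetric, so Proposition~\ref{smooth} applies to every $h_i$. One round of $k+1$ replacements therefore multiplies $\max_i\cE_R(f_i)$ by $O(m^{-c})$, at the cost of increasing $R$ and adding $O(m^2/n)$.

After $O(1)$ rounds we obtain bounded functions $f_1,\dots,f_k$ and an $R=O(1)$ such that these functions and the corresponding $h=h_0$ satisfy
\[
\cE_R(f_i)^2,\ \cE_R(h)^2\ll\frac{m^4}{n^2}\ll n^{-3/2}\qquad\text{and}\qquad\Var(h)\gg\delta^{O(1)}.
\]
By~(\ref{ms}), the nontrivial character ratios of a $3$-cycle are at most $1-c/n$. Hence $\Var(h)\ll n\,\E_{\sigma,\tau}|h(\sigma)-h(\sigma\tau)|^2$, and it suffices to prove that
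\begin{equation}\label{goal}
\E_{\sigma,\tau}|h(\sigma)-h(\sigma\tau)|^2\ll n^{-3/2}.
\end{equation}

Write $\tau=(p_1\ p_2\ p_3)$. If this triple is $R$-separated, then so are at least half of its extensions to $m$-tuples, unless $\kappa(\sigma)\gg n/m$. The latter event has probability $O(m^2/n^2)$. So the separated triples contribute $O(n^{-3/2})$ to~(\ref{goal}). The same is true with $f_i$ in place of $h$. The other triples have probability $O(1/n)$, so each $f_i$ satisfies the hypothesis of Lemma~\ref{acyclic}.

If a triple is not separated, then after a cyclic relabeling one of two things happens. Either $p_2=\sigma^jp_1$ with $0<|j|\leq2R$, or $p_1$ lies on a cycle of length $j\leq2R$ that avoids $p_2$ and $p_3$. In the second case $p_1=(\sigma\tau)^jp_3$, so the symmetry $(\sigma,\tau)\mapsto(\sigma\tau,\tau\1)$ reduces it to the first. For fixed $j$, the first case has probability $O(1/n)$.

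Let $g^\tau$ be obtained from $g$ by changing the value of $w_0$ from $\sigma$ to $\sigma\tau$, and keeping the values of the other elements of the $0$th basis. By the definition of $h$, it is now enough to show for each $i\geq1$ and each fixed $j\neq0$ that
\begin{equation}\label{last}
\E_{g,p_1,p_3}|f_i(w_i(g))-f_i(w_i(g^\tau))|^2\ll1/n,\qquad\text{where }\tau=(p_1\ \,\sigma^jp_1\ \,p_3).
\end{equation}
Here we omit the terms in which these three points are not distinct.

Perform the same modification on the free $F$-set $F\times\{1,3\}$. That is, let $w_0$ act as $w_0\gamma$, where $\gamma$ is the $3$-cycle on $(1,1),(w_0^j,1),(1,3)$. Then $w_i$ acts as $w_i\theta$, where $\theta$ is a product of conjugates of $\gamma^{\pm1}$. Except with probability $O(1/n)$, the map $\pi(u,l)=u(g)p_l$ is injective on a large ball, and then $w_i(g^\tau)$ is $w_i(g)$ times the transport of $\theta$ along $\pi$.

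Only edges on the two lines $\langle w_0\rangle\times\{1,3\}$ have been modified. In the new Schreier graph, each edge not labeled $w_0$ therefore still cuts off a tree, and lies on no cyclically reduced closed path. So every element of $F$ with a fixed point is conjugate to a power of $w_0$. No nontrivial power of $w_i$ has this form, so $w_i\theta$ has no finite orbit. Thus $\theta$ is acyclic on the finitely many $\langle w_i\rangle$-orbits that meet its support. Now~(\ref{last}) follows from Lemmas~\ref{expose}(b) and~\ref{acyclic}. This proves~(\ref{goal}), and we conclude that $\delta\ll n^{-c}$.
\end{proof}

\section{Deduction of Corollaries~\ref{cor1} and~\ref{cor2}}\label{cors}

Let $\ve=1/n$ if $G=A_n$, and let $\ve=e^{-n}$ if $G$ is classical of dimension $n$. We first show that, for bounded $f_i$,
\begin{equation}\label{avg}
\E_{x,y}\prod_{i=0}^kf_i(xv_i(y))=\prod_{i=0}^k\E f_i+O(\ve^c).
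\end{equation}
The words $xv_i$ are primitive and cyclically reduced, and each contains $x$ exactly once. So no two are conjugate up to inversion, and for $A_n$ the estimate~(\ref{avg}) is a case of Theorem~\ref{main}.

Now let $G$ be classical. After the substitutions $x=ab$ and $y\mapsto b\1yb$, the left-hand side of~(\ref{avg}) becomes $\E_y\Lambda(v_0(y),\dots,v_k(y))$. For $s_i=v_i(y)$, the set $\cD$ consists of the values of a fixed finite set of nontrivial words. Let $T$ be a ball about $1$ in the free group that contains these words. Fix linearly independent vectors $e_1,\dots,e_R\in V$, where $R=\lfloor n/(10|T|)\rfloor$. If the vectors $u(y)e_j$ with $u\in T$ and $j\in[R]$ are linearly independent, then the hypothesis of Theorem~\ref{trans}(ii) holds with this $R$.

To see that they usually are, reveal them in order of the length of $u$, as in~\cite{EJ}. Each step applies some $y_l^{\pm1}$ to a revealed vector $e$. If the revealed vectors are independent so far, then all that is known about $y_l^{\pm1}$ is its restriction to a subspace $U$ with $e\notin U$ and $\dim U\leq n/10$. The new vector is thus uniform on a translate of the orbit of $e$ under the pointwise stabilizer of $U$. By~\cite[Lemma 2.4]{LT}, this orbit has at least $\frac12|\F|^{n-\dim U-2}$ elements; the factor $\frac12$ allows for the index of $\Omega$ in $\mathrm{SO}$. So the new vector lies in the span of the earlier ones with probability at most $2|\F|^{2-4n/5}$. A union bound and Theorem~\ref{trans}(ii) give~(\ref{avg}).

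For each $t\in G$, apply~(\ref{avg}) to the functions $x\mapsto f_i(x)f_i(tx)$. Averaging over $t$ gives
\[
\E_y\Big(\E_x\prod_{i=0}^kf_i(xv_i(y))\Big)^2=\E_t\prod_{i=0}^k\E_xf_i(x)f_i(tx)+O(\ve^c).
\]
In a $D$-quasirandom group, $\E_t|\E_xf_i(x)f_i(tx)-(\E f_i)^2|\leq D^{-1/2}$ by~\cite[Lemma 1.3]{T}, and here we can take $D\gg\ve^{-c}$. So the right-hand side is $\prod_i(\E f_i)^2+O(\ve^c)$. Together with~(\ref{avg}), this proves Corollary~\ref{cor1}. The statement for quotients follows by pulling back the sets $S_i$.

A finite simple group of large rank is an alternating group or a quotient of a classical group of large dimension. This gives one direction of Corollary~\ref{cor2}.

Conversely, suppose that the ranks do not tend to infinity. By the classification of finite simple groups, there is a fixed $d$ such that infinitely many terms $G$ of the sequence embed in $\GL_d(\F)$ for some finite field $\F$. The Amitsur--Levitzki theorem~\cite{AL} states that any $d\times d$ matrices $y_1,\dots,y_{2d}$ satisfy
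\[
\sum_\pi\sgn(\pi)v_\pi(y)=0,\qquad\text{where }v_\pi(y)=y_{\pi(1)}\cdots y_{\pi(2d)}
\]
and $\pi$ ranges over the permutations of $[2d]$. By Parseval's identity, some additive character $\psi$ of the matrix ring has $|\E_{x\in G}\psi(x)|^2\leq1/|G|$. The functions $f_\pi(x)=\psi(\sgn(\pi)x)$ then satisfy $\prod_\pi f_\pi(xv_\pi(y))=1$ identically, while $|\prod_\pi\E f_\pi|\leq1/2$.

Each $f_\pi$ is a linear combination of indicator functions whose coefficients have absolute values summing to at most $4$. So for some sets $S_\pi\subset G$, the probability that $xv_\pi(y)\in S_\pi$ for all $\pi$ differs from the product of the densities by at least $\frac12 4^{-(2d)!}$. This word progression does not mix, which completes the proof of Corollary~\ref{cor2}.

\end{document}
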